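\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Z}{\mathbb{Z}}

\title{The Stable Rank of Diagonal Limits and of Crossed Products by Amenable Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We introduce a class of $C^*$-algebras that we call narrow, and show that a finite simple narrow algebra has stable rank one. Infinite dimensional simple limits of diagonal subhomogeneous algebras with diagonal maps are narrow, and so are their tensor products with arbitrary simple unital algebras. As an application we show that every simple crossed product of a compact Hausdorff space by a discrete amenable group has stable rank one. No hypothesis of freeness, dimension, comparison or Rokhlin type is needed.
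\end{abstract}
\maketitle

A band matrix over $C(X)$ is a limit of invertible matrices as soon as it has enough zero rows and matching zero columns. How many are needed depends on the width of the band, but not on the size of the matrix or the dimension of $X$. Facts of this kind lie behind the theorem of Elliott, Ho and Toms \cite{eht} that simple diagonal AH algebras have stable rank one, and behind its extension by Lutley \cite{lutley} and Alboiu--Lutley \cite{al} to simple limits of diagonal subhomogeneous (DSH) algebras, which settled the case of crossed products by minimal homeomorphisms. Here we isolate a version of the band condition that needs no matrix model. We use it to prove that \emph{every simple crossed product $C(X)\rtimes G$, with $X$ compact Hausdorff and $G$ discrete and amenable, has stable rank one}. We also prove that if $A$ is infinite dimensional and is either such a crossed product or a simple diagonal limit of DSH algebras, then $A\otimes B$ has stable rank one for every simple unital $B$ for which $A\otimes B$ is finite. The main theorem of \cite{lutley} is the case of a DSH limit with $B=\mathbb C$.

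The closest earlier result is that of Li and Niu \cite{ln}. They obtain stable rank one for free minimal actions of amenable groups with the uniform Rokhlin property (URP) and Cuntz comparison of open sets. This covers $\Z^d$ and, with work of Naryshkin \cite{nar1,nar2}, all FC groups. Bell, Geffen and Kerr \cite{bgk} streamlined the argument and extended it to product actions, again assuming the URP and comparison. Glasner and Liu \cite{gl} proved comparison for all actions of countable amenable groups on zero-dimensional spaces, which settles free minimal actions on finite dimensional spaces. They also report that the URP alone suffices \cite{gl2}. Ma and Wu \cite{mw} treat topologically free actions on the Cantor set with comparison. To our knowledge the general case was open even for free actions; compare the introduction of \cite{kp}. For tensor products, the question was raised in \cite{seth} for diagonal AH algebras, and results on crossed products with noncommutative coefficients appear in \cite{elnw}.

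Several ideas are borrowed. The reduction to zero divisors is due to R\o rdam \cite{ror1}, and its diagonal form for crossed products to Li and Niu. In place of Rokhlin towers we use Petridis's lemma on product sets \cite{pet}. The plan of section 4 is that of Glasner and Liu: prove that $3a\leq 2b$ implies $a\leq b$, and use this to absorb a remainder of which many copies fit in a fixed set. Their theorem does not apply to our spaces, so we prove the version we need in full. We do not prove that every minimal action has the URP or comparison.

In section 1 we define narrow algebras and show that the class is stable under tensor products. In section 2 we show that a narrow element with a large enough kernel is a product of approximately invertible elements. Section 3 treats DSH algebras. In section 4 we prove a comparison theorem for systems generated by a single function, and in section 5 we use it to show that simple crossed products by amenable groups are narrow. The main theorem is assembled in section 6.

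\section{Narrow Algebras}

We write $a\precsim b$ for Cuntz subequivalence, $a\sim b$ for Cuntz equivalence, and $\otimes$ for the minimal tensor product. Recall that $x^*x\sim xx^*$, that $a+b\precsim a\oplus b$ with equivalence when $ab=0$, and that in a commutative algebra $a\precsim b$ exactly when $\{a>0\}\subseteq\{b>0\}$. We use two further facts about positive elements \cite[Section 2]{ror2}.
\begin{enumerate}
\item[(C1)] If $\|a-b\|<\epsilon$ then $(a-\epsilon)_+\precsim b$.
\item[(C2)] If $m\precsim h$ in $A$, and $\psi\geq0$ is continuous and vanishes near $0$, then $\psi(m)=v^*v$ for some $v\in\overline{hA}$.
\end{enumerate}

Let $A$ be unital and let $D=C(X)$ be a commutative $C^*$-subalgebra containing $1$. Fix a continuous $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. A self-adjoint $f\in D$ determines a chain
$$e_j=\chi(f-j)\qquad(j\in\Z).$$
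We have $e_{j+1}e_j=e_j$ for all $j$, while $e_j=0$ for $j\ll0$ and $e_j=1$ for $j\gg0$.

\begin{dfn}\label{width} Let $b$ be a positive element of a matrix algebra over $A$. A set $\mathcal F\subseteq A$ has {\em width at most $b$} if there are a self-adjoint $f\in D$ and positive contractions $m_j\in D$, for $j\in\Z$, such that $m_j\precsim b$ and
$$(1-m_j)(1-e_{j-1})\,a\,e_{j+1}=0\qquad(a\in\mathcal F\cup\{1\},\ j\in\Z).$$
We say $A$ is {\em narrow over $D$} if, for every non-zero $b\in A_+$, each finite subset of $A$ can be approximated arbitrarily well by a set of width at most $b$. We say $A$ is {\em narrow} if it is narrow over some $D$.\end{dfn}

The case $a=1$ says that the steps of the chain are small. The general case says that $a$ carries the range of each $e_j$ into itself, up to a small piece. If $\{a\}$ has width at most $b$ then so does $\{dad\}$ for every $d\in D$.

\begin{lemma}\label{below} Suppose that $A$ is narrow over $C(X)$, that $b\in A_+$ is non-zero, and that $V\subseteq X$ is open and non-empty. Then there is a non-zero $h\in C_0(V)_+$ with $h\precsim b$.\end{lemma}
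\begin{proof} Take $e_j$ and $m_j$ as in Definition~\ref{width}. The functions $e_{j+1}-e_j=(1-e_j)(1-e_{j-1})e_{j+1}$ sum to $1$, and $m_j$ acts as a unit on $e_{j+1}-e_j$. So some $m_j$ is non-zero at a point of $V$. Multiply it by a suitable function in $C_0(V)_+$.\end{proof}

\begin{lemma}\label{tensor} Suppose that $A$ is simple, infinite dimensional and narrow over $D$, and that $B$ is simple and unital. Then $A\otimes B$ is narrow over $D\otimes1$.\end{lemma}
\begin{proof} Let $b\in(A\otimes B)_+$ be non-zero. By Kirchberg's slice lemma \cite[Lemma 4.1.9]{ror3} there are non-zero $c\in A_+$ and $d\in B_+$ with $c\otimes d\precsim b$. Since $B$ is simple, $1\precsim d^{\oplus n}$ for some $n$. Since $A$ is simple and not of type I, there is a non-zero $c'\in A_+$ with $c'^{\oplus n}\precsim c$ \cite[Lemma 2.4]{phi}. Hence
$$c'\otimes1\precsim c'^{\oplus n}\otimes d\precsim c\otimes d\precsim b.$$
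If $\mathcal F\subseteq A$ has width at most $c'$, then the linear span of $\mathcal F\otimes B$ has width at most $c'\otimes 1$. The lemma follows.\end{proof}

\section{Approximately Invertible Elements}

In this section $A$ is unital and $D=C(X)\subseteq A$ is as above. The set $\overline{\GL(A)}$ is closed under multiplication. This allows a fixed part of the kernel of an element to be used many times over.

\begin{lemma}\label{absorb} Let $c,p\in A_+$, and let $r_1,r_2\in A$ satisfy $r_1^*r_2=0$ and $pr_1=pr_2=0$. Then for all $\alpha_1,\alpha_2,\beta_1,\beta_2\in A$,
$$p\,(c+\alpha_1r_1^*r_1\beta_1+\alpha_2r_2^*r_2\beta_2)\,p\in\overline{\GL(A)}.$$\end{lemma}
\begin{proof} Put $d=pcp$, $\xi=p(\alpha_1r_1^*+\alpha_2r_2^*)$ and $\eta=(r_1\beta_1+r_2\beta_2)p$. The element in question is $d+\xi\eta$. Since $\xi p=0=p\eta$, we have $\xi^2=\eta^2=\xi d=d\eta=0$. For $t>0$ it follows that
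$$(1+t^{-1}\xi)(d+t^2)(1+t^{-1}\eta)=d+\xi\eta+t(\xi+\eta)+t^2.$$
The three factors on the left are invertible. Let $t\to0$.\end{proof}

\begin{lemma}\label{sweep} Let $k,h_1,h_2,h_3\in D$ be positive contractions with pairwise disjoint closed supports, and suppose $b\precsim h_i$ for $i=1,2,3$. If $ka=ak=a$ and $\{a\}$ has width at most $b$, then $a\in\overline{\GL(A)}$.\end{lemma}
\begin{proof} Choose positive contractions $k',p\in D$ with
$$k'k=k,\qquad k'h_1=0,\qquad pk'=k',\qquad ph_1=h_1,\qquad ph_2=ph_3=0.$$
Take $e_j$ and $m_j$ as in Definition~\ref{width}, and write $g_j=1-e_{j-1}$. By (C2) there is $v_j\in\overline{h_1A}$ with $v_j^*v_j=(2m_j-1)_+$. Let $q_j=\psi(m_j)$, where $\psi\geq 0$ vanishes near $0$ and equals $1$ on $[1/2,1]$. Then
\begin{equation}\label{units}
v_jq_j=v_j,\qquad q_jg_je_{j+1}=g_je_{j+1},\qquad v_j^*v_j\,g_jae_j=g_jae_j.
\end{equation}

Define
$$y_j=ae_j,\qquad z_j=(1-e_j)k,\qquad T_j=y_j+z_j+v_jg_jy_j.$$
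One may think of $y_j$ as the output computed so far and of $z_j$ as the input not yet read. The last term keeps a copy, under $h_1$, of the part of the output that overlaps the input. We have $T_j=k$ for $j\ll0$ and $T_j=a$ for $j\gg0$. Since $k\in\overline{\GL(A)}$, it suffices to show that $T_{j+1}\in\overline{\GL(A)}\,T_j$ for every $j$.

We have $k'v_j=0$, and $k'$ acts as a left unit on $y_j$ and $z_j$. Together with \eqref{units} this gives
$$k'T_j=y_j+z_j,\qquad v_j^*T_j=g_jy_j.$$
Put $Z_j=g_jk'-v_j^*$. As $g_jz_j=z_j$, we obtain $Z_jT_j=z_j$ and $(k'-Z_j)T_j=y_j$. Next, $e_{j+1}-e_j=e_{j+1}(1-e_j)$ and $a=ak$, so
$$y_{j+1}=y_j+ae_{j+1}z_j,\qquad z_{j+1}=z_j-e_{j+1}z_j.$$
Therefore $T_{j+1}=x_jT_j$, where
$$x_j=k'+(a-1)e_{j+1}Z_j+v_{j+1}g_{j+1}(k'-Z_j+ae_{j+1}Z_j).$$

By \eqref{units}, $e_{j+1}Z_j=q_je_{j+1}Z_j$ and $v_{j+1}=v_{j+1}q_{j+1}$. So $x_j$ has the form $k'+\alpha_1q_j\beta_1+\alpha_2q_{j+1}\beta_2$. By (C2) we may write $q_j=r_1^*r_1$ and $q_{j+1}=r_2^*r_2$ with $r_1\in\overline{h_2A}$ and $r_2\in\overline{h_3A}$. Lemma~\ref{absorb} now gives $px_jp\in\overline{\GL(A)}$. Finally $pT_i=T_i$ for all $i$, so $T_{j+1}=(px_jp)T_j$.\end{proof}

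The next lemma moves an approximate kernel into $D$.

\begin{lemma}\label{zero} Suppose that $A$ is simple and narrow over $C(X)$, and that $X$ has no isolated points. Let $a\in A$ fail to be left invertible, let $\epsilon>0$, and let $V\subseteq X$ be open and non-empty. Then there are a unitary $u\in A$ and a non-empty open $V'\subseteq V$ such that $\|aux\|\leq\epsilon\|x\|$ for all $x\in C_0(V')$.\end{lemma}
\begin{proof} Choose disjoint non-empty open sets $V_0,V_1\subseteq V$ and a non-zero $h_1\in C_0(V_1)_+$. Represent $A$ irreducibly, hence faithfully. There are unit vectors $\zeta_1$ in the range of $h_1$ and $\zeta_2$ with $\|a\zeta_2\|<\epsilon$. By Kadison's transitivity theorem, $u_1\zeta_1=\zeta_2$ for some unitary $u_1\in A$. Hence
$$c=\big(h_1(\epsilon^2-u_1^*a^*au_1)h_1\big)_+$$
is non-zero. For $x\in cA$ we have $x^*h_1(\epsilon^2-u_1^*a^*au_1)h_1x\geq0$. So, putting $c'=h_1c^2h_1\neq0$, we get $\|au_1y\|\leq\epsilon\|y\|$ for all $y\in\overline{h_1cA}=\overline{c'A}$.

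By Lemma~\ref{below} there is $h\in C_0(V_0)_+$ of norm one with $h\precsim c'$. Let $V'=\{h>1/2\}$. By (C2) there is $r\in\overline{c'A}$ such that $r^*r$ lies in $C_0(V_0)$ and equals $1$ on $V'$. As $r\in\overline{h_1A}$, we have $r^2=0$ and $r^*x=0$ for $x\in C_0(V')$. For such $x$, then, $(r-r^*)x=rx$ and $(r-r^*)^2x=-x$. The unitary $u_2=\exp(\frac\pi2(r-r^*))$ therefore satisfies $u_2x=rx\in\overline{c'A}$. Take $u=u_1u_2$.\end{proof}

\section{Diagonal Subhomogeneous Algebras}

We recall the definitions of \cite{lutley}. A {\em DSH algebra} $B\subseteq\bigoplus_{i=1}^lC(X_i,M_{n_i})$ is an iterated pullback over closed sets $Y_i\subseteq X_i$, with $Y_1=\emptyset$, in which the gluing conditions have the form
$$a(y)=\mathrm{diag}(a(x_1),\ldots,a(x_t))\qquad(y\in Y_i).$$
Here $x_1,\dots,x_t$ are points of earlier spaces that depend only on $y$. A map $\phi$ between DSH algebras is {\em diagonal} if each $\phi(a)(y)$ is given by a formula of the same kind.

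Evaluation at a point of $X_i\setminus Y_i$ is onto $M_{n_i}$, and every evaluation is a diagonal sum of such evaluations. We call its summands {\em blocks}. The diagonal elements of $B$ form a commutative algebra $D(B)$. We regard them as functions of the {\em position} $(x,k)$, where $x\in X_i$ and $1\leq k\leq n_i$, and we usually suppress $x$. An element $a$ has {\em radius at most $R$} if $a(x)_{k,k'}=0$ for all $x$ whenever $|k-k'|\geq R$.

For the next two lemmas, suppose that every irreducible representation of $B$ has dimension at least $L$, and let $N=\max n_i$. The first lemma plays the role of the indicator functions of \cite[Section 3]{lutley}.

\begin{lemma}\label{shift} There is $s\in B$ whose only non-zero entries are subdiagonal entries $\sigma(x,k)=s(x)_{k,k-1}\in[0,1]$, with the following property. Set $\sigma(x,1)=\sigma(x,n_i+1)=0$ for $x\in X_i$. Then for each $x$, any two distinct indices at which $\sigma<1$ differ by at least $L$.\end{lemma}
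\begin{proof} For $a\in B$ let $s_a$ have subdiagonal entries $\min(1,|a_{k,k-1}|)$ and zeros elsewhere. The gluing conditions show that $s_a\in B$, and that entrywise maxima of such elements lie in $B$. Let $x\in X_i$ and $1\leq k<k'\leq n_i+1$, with $k'-k<L$. Blocks have size at least $L$, so one of $k,k'$ is neither $n_i+1$ nor the first index of a block at $x$. Hence some $s_a$ has entry $1$ at that index throughout a neighbourhood of $x$. By compactness, the maximum of finitely many $s_a$ will do.\end{proof}

We identify $\sigma$ with $(ss^*)^{1/2}\in D(B)$ and put $z=1-\sigma$. For $d\in D(B)$, the element $s^mds^{*m}$ is diagonal. Its value at $k+m$ is $d(k)\sigma(k+1)^2\cdots\sigma(k+m)^2$, and it vanishes at the first $m$ indices. Write $d_m=s^mzs^{*m}$. If $z(k)>0$ and $0\leq m<L$, then $k+m\leq n_i$ and $d_m(k+m)=z(k)$.

\begin{lemma}\label{dshlemma} With this notation, the following hold.
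\begin{enumerate}
\item Let $c\in B_+$ have radius at most $L$, and let $\pi$ be a homomorphism with $\pi(c)\neq0$. Then there is $h\in D(B)_+$ with $h\precsim c$ and $\pi(h)\neq0$.
\item Suppose $h\in D(B)_+$ is non-zero somewhere among any $P$ consecutive positions, and $nP\leq L$. Then $z^{\oplus n}\precsim h$.
\item If $1\leq R\leq L$, the set of elements of radius at most $R$ has width at most $z^{\oplus(3R+7)}$.
\end{enumerate}\end{lemma}
\begin{proof} (1) The diagonal part $E(c)$ of $c$ lies in $D(B)$ and satisfies $c\leq NE(c)$, so $\pi(E(c))\neq0$. Given $k$, let $k'\leq k$ be the last index with $\sigma(k')=0$. Then $d_{k-k'}(k)>0$, and so $\sum_{m<N}d_m^2$ is invertible. The non-zero entries of each $d_m$ are at least $L$ apart, so $d_mcd_m=d_m^2E(c)$. One of these elements has non-zero image under $\pi$, and we take it as $h$.

(2) The elements $hd_m$, for $0\leq m<L$, are mutually orthogonal. Moreover $hd_m\sim c_m$, where $c_m=z^{1/2}s^{*m}hs^mz^{1/2}$ is diagonal, with value $z(k)h(k+m)$ at each $k$ in the support of $z$. So $z$ is subequivalent to the sum of any $P$ consecutive $c_m$. Hence $z^{\oplus n}\precsim\bigoplus_{m<L}c_m\sim\sum_{m<L}hd_m\precsim h$.

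(3) Define $f(1)=0$ and
$$f(k)=\min\big(f(k-1)+1,\ 2N\sigma(k)\big).$$
Since $\sigma$ vanishes at the first index of each block, the recursion restarts there, and $f\in D(B)$. We have $f<N$. So $f(k)\leq f(k-1)+1$, with equality whenever $\sigma(k)\geq1/2$.

Let $\eta\geq0$ be a continuous function that is positive exactly on an open interval of length one. We claim that $\eta(f)\precsim z$. Given $k$, let $k'\leq k$ be the last index with $f(k')=2N\sigma(k')$. Then $z(k')>0$, $\sigma$ is positive on $(k',k]$, and $f(k)=k-k'+2N\sigma(k')$. Comparing supports, we get
$$\eta(f)\precsim\sum_{m<N}s^m\,\eta(m+2N\sigma)z\,s^{*m}.$$
The elements $\eta(m+2N\sigma)z$ are mutually orthogonal and their sum is subequivalent to $z$. This proves the claim.

Now use the chain $e_j=\chi(-f-j)$. Fix $j$ and put $t=-j$. Suppose that $a$ has radius at most $R$ and that the $(k,k')$ entry of $(1-e_{j-1})ae_{j+1}$ is non-zero. Then $f(k)<t+1$, $f(k')>t-2$ and $|k-k'|<R$. If $k'\geq k$, or if $\sigma\geq1/2$ on $(k',k]$, it follows that $f(k)\in[t-R-2,t+1]$. Otherwise $z>1/2$ at some index in $(k',k]$, and then $\sum_{m<R}d_m(k)>1/2$. Choose $2R+7$ functions $\eta_i$ as above whose sum is $1$ on $[t-R-2,t+1]$. Then
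$$m_j=\min\Big(1,\ \sum_i\eta_i(f)+2\sum_{m<R}d_m\Big)$$
equals $1$ at all such $k$, and $m_j\precsim z^{\oplus(3R+7)}$.\end{proof}

\begin{theorem}\label{dsh} An infinite dimensional simple limit $A=\lim(A_j,\phi_j)$ of DSH algebras with diagonal maps is narrow.\end{theorem}
\begin{proof} Diagonal maps carry $D(A_j)$ into $D(A_{j+1})$. Let $D\subseteq A$ be the closure of the union of their images. The least dimension $L_j$ of an irreducible representation of $A_j$ tends to infinity. Indeed, otherwise there would be a $d$ such that the compact sets of unital homomorphisms $A_j\to M_d$ are all non-empty, and their inverse limit would give a finite dimensional representation of $A$. Note also that if the matrices of $A_j$ have size at most $R$, then the image of $A_j$ in each later algebra consists of elements of radius at most $R$.

Let $b\in A_+$ be non-zero. By (C1), some positive element of some $A_j$ has a non-zero image in $A$ that is subequivalent to $b$. By Lemma~\ref{dshlemma}(1), applied at a later stage, there is a positive diagonal element $h$ with the same property. Since $A$ is simple and unital, $h$ becomes full in some $A_{j'}$, and so is non-zero at every point there. Let $P$ be twice the largest matrix size of $A_{j'}$. At every later stage, $h$ is non-zero somewhere among any $P$ consecutive positions.

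Now let $\mathcal F$ be a finite subset of some $A_i$, whose matrices have size at most $R$. Choose $l\geq i,j'$ with $L_l\geq(3R+7)P$. By Lemma~\ref{dshlemma}(2) and (3), the image of $\mathcal F$ in $A_l$ has width at most $h$. Its image in $A$ therefore has width at most $b$.\end{proof}

\section{Comparison of Small Sets}

Throughout this section a discrete amenable group $G$ acts minimally on a compact Hausdorff space $Y$. We fix a non-zero continuous $\varphi:Y\to[0,1]$ {\em whose translates separate the points of $Y$}, and we put $U=\{\varphi>0\}$. We will show that every closed set of small enough measure is subequivalent to fifteen copies of $U$.

Let the amenable group $H=G\times\Z$ act on $Z=Y\times\Z$. We call the sets $Y\times\{n\}$ {\em levels}, and identify $Y$ with level $0$. All the subsets of $Z$ that we compare will meet only finitely many levels. We write $S\sqcup S'$ for the union of copies of $S$ and $S'$ shifted to disjoint sets of levels, and $nS$ for the $n$-fold such union.

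For $S$ compact and $V$ open, $S\prec V$ means that there are compact sets $C_1,\dots,C_n$ covering $S$, and $s_1,\dots,s_n\in H$, such that the sets $s_iC_i$ are pairwise disjoint subsets of $V$. This is the subequivalence of \cite{kerr}. By normality, the $C_i$ may always be enlarged to compact neighbourhoods of themselves.

We begin with a greedy step that loses nothing at boundaries; compare \cite{nar1}.

\begin{lemma}\label{move} Let $S$ be compact, let $V$ and $O$ be open, let $P\subseteq S$ be relatively clopen, and let $s\in H$. Put $M=P\cap s^{-1}V$. Then $S\setminus M$ is compact and $V\setminus sM$ is open. If $S\setminus M\prec(V\setminus sM)\sqcup O$, then $S\prec V\sqcup O$.\end{lemma}
\begin{proof} The set $M$ is open in $S$, and $V\setminus sM=V\setminus sP$. This gives the first statement. For the second, choose compact sets witnessing the hypothesis whose interiors cover $S\setminus M$. The part of $S$ outside these interiors is a compact subset of $M$. It is carried by $s$ into $sM$, which the other sets avoid.\end{proof}

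We call the passage from $(S,V)$ to $(S\setminus M,V\setminus sM)$ the {\em move} $(P,s)$. It {\em serves} the points of $M$ and {\em uses} the points of $sM$. In a sequence of moves, $P$ is understood to be intersected with the set of points not yet served. Let $R$ be the compact set left unserved by a finite sequence of moves. By backward induction,
\begin{equation}\label{remainder}
R\prec O\quad\text{implies}\quad S\prec V\sqcup O.
\end{equation}

\begin{lemma}\label{count} Let $S$ be compact and $V$ open. If each fibre $\{y\}\times\Z$ contains at least as many points of $V$ as of $S$, then $S\prec V$.\end{lemma}
\begin{proof} Make the moves $(S,(1,n))$ for all differences $n$ between a level of $V$ and a level of $S$. If a point were left unserved, all the points of $V$ in its fibre would have been used by other points of $S$ in that fibre. This contradicts the hypothesis.\end{proof}

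The next lemma is the only place where the separation hypothesis on $\varphi$ is used. It is a general position argument, in the spirit of the small boundary arguments of \cite{lin}. What matters is that the cost is one copy of $U$, however many levels $S$ occupies.

\begin{lemma}\label{cut} Let $S\subseteq Z$ be compact and let $\mathcal O$ be an open cover of $S$. There is a set $S'\subseteq S$ which is a finite disjoint union of compact sets, each contained in a member of $\mathcal O$, such that $\overline{S\setminus S'}\prec U$.\end{lemma}
\begin{proof} By compactness there are a finite $F\subseteq G$ and $\epsilon>0$ with the following property. A subset of $S$ lies in a member of $\mathcal O$ whenever it lies in one level and each function $(y,n)\mapsto\varphi(gy)$, $g\in F$, varies on it by less than $\epsilon$.

For each $g\in F$ and each level $n$ meeting $S$, choose a finite union $J_{g,n}\subseteq(0,1)$ of closed intervals such that the components of $[0,1]\setminus\mathrm{int}(J_{g,n})$ have length less than $\epsilon$. We can arrange that the sets $J_{g,n}$ are pairwise disjoint. Put
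$$S'=\{(y,n)\in S:\varphi(gy)\notin\mathrm{int}(J_{g,n})\text{ for all }g\in F\}.$$
Partition $S'$ according to the level and the components in which the numbers $\varphi(gy)$ lie. This gives the required decomposition. The closure of $S\setminus S'$ is covered by the compact sets $\{y:\varphi(gy)\in J_{g,n}\}\times\{n\}$. The elements $(g,-n)$ carry these onto the pairwise disjoint subsets $\varphi^{-1}(J_{g,n})$ of $U$.\end{proof}

Part (1) of the following lemma is our substitute for \cite[Theorem B]{gl}.

\begin{lemma}\label{halve} Let $S\subseteq Z$ be compact and $V\subseteq Z$ open.
\begin{enumerate}
\item If $3S\prec2V$, then $S\prec V\sqcup2U$.
\item If $2S\prec2V$ and $\ell\geq1$, there is a compact set $R$ with $\ell R\prec V$, such that $S\prec V\sqcup2U\sqcup O$ for every open $O$ with $R\prec O$.
\end{enumerate}\end{lemma}
\begin{proof} Let $d=3$ in case (1) and $d=2$ in case (2). The hypothesis gives finitely many open sets $O_i$ and elements $s_i\in H$ such that $s_iO_i\subseteq V$, each point of $S$ lies in at least $d$ of the $O_i$, and each point of $Z$ lies in at most two of the $s_iO_i$.

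Apply Lemma~\ref{cut} to the cover of $S$ by $d$-fold intersections of the $O_i$, obtaining $S'$. Assign to each piece of $S'$ exactly $d$ indices $i$ for which it lies in $O_i$. Restrict these $O_i$ to pairwise disjoint neighbourhoods of the pieces, and reindex. We may then assume that each $C_i=O_i\cap S'$ is compact, and that each point of $S'$ lies in exactly $d$ of the $C_i$.

\smallskip\noindent{\em The graphs.} For $x\in Z$ we define a bipartite multigraph $\Gamma^+(x)$. Its vertices are two copies of $H$, called {\em sources} and {\em targets}. It has an edge labelled $i$ from the source $g$ to the target $s_ig$ whenever $gx\in O_i$. Define the subgraph $\Gamma^-(x)$ in the same way, using $C_i$. Every target has degree at most two. A source $g$ with $gx\in S'$ has the same $d$ edges in both graphs. Right multiplication by $g$ identifies $\Gamma^\pm(gx)$ with $\Gamma^\pm(x)$. Since the vertices are group elements, stabilizers will play no role.

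Let $\Sigma$ be the set of all products $s_j^{-1}s_i$. Two sources with a common neighbour differ by left multiplication by an element of $\Sigma$. By amenability there is a finite $W\subseteq H$ with
\begin{equation}\label{folner}
|W\cap\tau W|>\tfrac23|W|\qquad(\tau\in\Sigma).
\end{equation}
Fix an even $r\geq2|W|+2$, with $r\geq2\ell$ in case (2).

Let $\Gamma$ be a subgraph of some $\Gamma^+(x)$, let $g$ be a source, and let $u$ be a neighbour of $g$. For $\rho\in W^{-1}g$, consider the sources that are joined to $g$ by a path all of whose sources lie in $W\rho$; we count $g$ among them. Let $w_\rho(g,u)$ be the proportion of these that are reached by such a path which is simple and begins with the step from $g$ to $u$. Put
$$w(g,u)=\frac1{|W|}\sum_{\rho\in W^{-1}g}w_\rho(g,u).$$
This number is unchanged by right translation, and depends only on the ball of radius $2|W|$ about $g$ in $\Gamma$.

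\smallskip\noindent{\em The moves.} Each $x_0\in S'$ has a neighbourhood whose points $x$ satisfy
$$gx\in C_i\ \Longrightarrow\ gx_0\in C_i\ \Longrightarrow\ gx\in O_i$$
for all $i$ and all $g\in\Sigma^r$. Apply Lemma~\ref{cut} to $S'$ and this cover, obtaining $S''$. For each piece $P$ of $S''$, take a corresponding $x_0$, and let $\Gamma^P$ be formed by the edges of $\Gamma^-(x_0)$ with source in $\Sigma^r$. Then for every $x\in P$,
\begin{equation}\label{snapshot}
\Gamma^P\subseteq\Gamma^+(x),\text{ and $\Gamma^P$ contains all edges of $\Gamma^-(x)$ with source in $\Sigma^r$.}
\end{equation}
Let $u_P$ be a neighbour of the source $1$ in $\Gamma^P$ that minimizes $w(1,u)$.

Starting from $(S'',V)$, we make two rounds of moves. In the first round we make the move $(P,u_P)$ for each piece $P$. In the second we take the pieces one at a time, and make the moves $(P,u)$ for all targets $u$ within distance $r$ of the source $1$ in $\Gamma^P$, in order of increasing distance. Let $R$ be the set left unserved. Both $\overline{S\setminus S'}$ and $\overline{S'\setminus S''}$ are subequivalent to $U$. So by \eqref{remainder} it suffices to prove that $R=\emptyset$ in case (1), and that $\ell R\prec V$ in case (2).

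\smallskip\noindent{\em Unserved points lie in disjoint trees.} Fix $x\in Z$. Call a source $g$ {\em active} if $gx\in S''$. Call it {\em waiting} at a given stage if, in addition, $gx$ has not yet been served. Call a target $u$ {\em used} if $ux$ has been used. Let $\Delta$ be the subgraph of $\Gamma^+(x)$ consisting of all sources, the used targets, and all edges at used targets. We claim that at every stage:
\begin{itemize}
\item[$(*)$] a component of $\Delta$ that contains a waiting source is a tree, contains no other waiting source, has only active sources, and has only targets of degree two.
\end{itemize}

This is clear at the start. In one move, certain waiting sources take pairwise distinct unused targets. Each such target is adjacent to the component of the source that takes it. In the first round this is immediate from \eqref{snapshot}. In the second, consider a shortest path to the target in the translate of $\Gamma^P$ based at the source. The source has already tried the intermediate targets on this path without being served, so they are used.

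A newly used target thus has one edge to the component of the source that took it, and at most one other edge. If there is another, draw an arrow from the first component to the component at the end of that edge. By $(*)$, at most one arrow leaves each old component. Let $T$ be the old component of a source that is still waiting after the move. No arrow leaves $T$. By induction along paths starting at $T$, the old components connected to $T$ form a tree in which all arrows point towards $T$. Each of them other than $T$ emits an arrow. It therefore satisfied $(*)$, its waiting source has just been served, and the target taken has degree two. This proves $(*)$ after the move.

Now let $x\in R$, and let $T$ be the final component of the source $1$. We show by induction on the distance that the ball $\mathcal B$ of radius $r$ about $1$ in $\Gamma^+(x)$ lies in $T$. A source adjacent to a target of $T$ lies in $T$. A target reached within $r$ steps by a path whose sources lie in $T$ is reached in $\Gamma^-(x)$, because those sources are active. By \eqref{snapshot} it was tried in the second round, so it is used and lies in $T$. Thus $\mathcal B$ is a tree contained in $\Gamma^-(x)$. In it, every target has degree two, and every source at distance less than $r$ from $1$ has degree $d$.

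\smallskip\noindent{\em Case} (1). Suppose $x\in R$ lies in the piece $P$, and put $u=u_P$. Since $x$ was not served in the first round, the target $u$ was used in that round by its other neighbour $g$. By \eqref{snapshot}, the balls of radius $2|W|$ from which the sources $1$ and $g$ made their choices are the corresponding balls of the tree $\mathcal B$. So we may compute $w$ in $\mathcal B$.

In a tree, the values of $w$ at the three neighbours of a source sum to at most one. Hence $w(1,u)\leq1/3$ and $w(g,u)\leq1/3$. On the other hand, if $W\rho$ contains both $1$ and $g$, then $w_\rho(1,u)$ and $w_\rho(g,u)$ are the proportions of the sources of one finite tree lying on the two sides of $u$. Their sum is $1$. By \eqref{folner} this happens for more than $\frac23|W|$ values of $\rho$, so $w(1,u)+w(g,u)>2/3$. This contradiction shows that $R=\emptyset$.

\smallskip\noindent{\em Case} (2). For $u\in H$, let $R_u$ be the set of $x\in R$ for which the target $u$ is within distance $r$ of the source $1$ in $\Gamma^-(x)$. These sets are compact, finitely many are non-empty, and $uR_u\subseteq V$. The description of $\mathcal B$ shows that each $x\in R$ lies in at least $r/2\geq\ell$ of them.

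The sets $uR_u$ are pairwise disjoint. Indeed, suppose that $y\in uR_u\cap u'R_{u'}$. In $\Gamma^+(y)$ the sources $u^{-1}$ and $u'^{-1}$ are both waiting at the end, and both of their components contain the target $1$. So $u=u'$ by $(*)$.

Choose open sets $V_u\supseteq R_u$ such that the $uV_u$ are still pairwise disjoint subsets of $V$. By Lemma~\ref{count}, $\ell R\prec\bigsqcup_uV_u$, and hence $\ell R\prec V$.\end{proof}

\begin{theorem}\label{comparison} There is $\delta>0$ such that $S\prec15U$ for every closed $S\subseteq Y$ satisfying $\mu(S)<\delta$ for all invariant regular Borel probability measures $\mu$.\end{theorem}
\begin{proof} If $n\geq1$ and $3^nR\prec(2^n+4)U$, then Lemma~\ref{halve}(1) gives $3^{n-1}R\prec(2^{n-1}+4)U$. Iterating, we obtain $R\prec5U$.

Next suppose that $2T\prec2mU$. Choose $n$ with $2^n+4\geq m$, and apply Lemma~\ref{halve}(2) with $V=mU$ and $\ell=3^n$. The remainder satisfies $R\prec5U$ by the first paragraph, so $T\prec(m+7)U$. In particular, $2^nS\prec(2^n+14)U$ implies $2^{n-1}S\prec(2^{n-1}+14)U$. It therefore suffices to find an $n$ with $2^nS\prec2^nU$.

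By minimality, $Y=\bigcup_{g\in F}gU$ for some finite $F$. Put $\delta=1/(2|F|)$, and let $S$ be as in the statement. There is a finite non-empty $K\subseteq G$ with $\sum_{k\in K}1_S(ky)\leq\delta|K|$ for all $y$. Otherwise, a weak$^*$ cluster point of orbit averages over F\o lner sets would be an invariant measure giving the closed set $S$ measure at least $\delta$. With $q=\lfloor\delta|K|\rfloor$ we get
$$\sum_{k\in K}1_{k^{-1}S}\leq q\sum_{g\in F}1_{gU}.$$
Lemma~\ref{count} gives $|K|S\prec q|F|\,U$. Since $q|F|\leq|K|/2$, we may take $n$ with $2^n\leq|K|<2^{n+1}$.\end{proof}

\section{Crossed Products}

Let $G$ be a discrete amenable group. We need a chain of almost invariant sets that exhausts the space in small steps. Petridis's lemma \cite[Proposition 2.1]{pet} yields a F\o lner set $K$ for which {\em every} set of the form $KC$ is almost invariant. We include its short proof. All measures below are regular Borel probability measures.

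\begin{lemma}\label{petridis} Let $F\subseteq G$ be a finite set containing $1$, and let $\epsilon>0$. There is a finite non-empty $K\subseteq G$ such that $\mu(FKC\setminus KC)\leq\epsilon$ for every compact $G$-space $Y$, every invariant measure $\mu$ and every closed $C\subseteq Y$.\end{lemma}
\begin{proof} Choose a finite non-empty $K_0$ with $|FK_0|\leq(1+\epsilon)|K_0|$. Among its non-empty subsets, let $K$ minimize $\lambda=|FK|/|K|$. Then $\lambda\leq1+\epsilon$.

We claim that $|FKT|\leq\lambda|KT|$ for all finite $T\subseteq G$. Adjoin an element $t$ to $T$, and put $K'=\{k\in K:kt\in KT\}$. Then $|KT|$ grows by $|K|-|K'|$, while $|FKT|$ grows by at most $|FK|-|FK'|\leq\lambda(|K|-|K'|)$. The claim follows by induction.

For a finite $\Phi\subseteq G$ put $\Phi'=(FK)^{-1}\Phi$. Given $y\in Y$, let $T=\{t\in\Phi':ty\in C\}$. Then
$$\{g\in\Phi:gy\in FKC\}\subseteq FKT,\qquad KT\subseteq\{g\in K\Phi':gy\in KC\}.$$
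Applying the claim and integrating over $y$, we get $|\Phi|\,\mu(FKC)\leq\lambda|K\Phi'|\,\mu(KC)$. Letting $\Phi$ run through a F\o lner net gives $\mu(FKC)\leq\lambda\mu(KC)$.\end{proof}

\begin{lemma}\label{height} Let $G$ act minimally on an infinite compact Hausdorff space $Y$. Let $F\subseteq G$ be a finite set containing $1$, and let $\delta>0$. There is a continuous $f:Y\to\mathbb R$ such that the closed sets
$$S_j=\{f\geq j-1\}\cap F\{f\leq j+2\}\qquad(j\in\Z)$$
satisfy $\mu(S_j)<\delta$ for every invariant measure $\mu$.\end{lemma}
\begin{proof} Take $K$ from Lemma~\ref{petridis} with $\epsilon=\delta/2$, and fix $0<\theta<\delta/(8|K|)$. Orbits are infinite, so there are non-empty open sets with any prescribed number of pairwise disjoint translates. Hence there is a continuous $\psi:Y\to[0,1]$, taking the value $1$, with $\mu(\psi>0)\leq\theta$ for all invariant $\mu$. Choose $g_1,\dots,g_n$ such that the sets $g_i^{-1}\{\psi>1/2\}$ cover $Y$, and put
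$$f_0(y)=\min_{1\leq i\leq n}\big(i+2n(1-\psi(g_iy))\big).$$
Then $f_0<2n$, so the minimum is attained only at indices with $\psi(g_iy)>0$. Let $I$ be a half-open interval of length one. The set $f_0^{-1}(I)$ is covered by the sets $g_i^{-1}E_i$, where
$$E_i=\{\psi>0\}\cap\{2n(1-\psi)\in I-i\}.$$
The $E_i$ are pairwise disjoint, so $\mu(f_0^{-1}(I))\leq\theta$.

Now put $f(y)=\min_{k\in K}f_0(k^{-1}y)$. Then $\mu(f^{-1}(I))\leq|K|\theta$, and $\{f\leq t\}=K\{f_0\leq t\}$ for all $t$. Therefore
$$\mu(S_j)\leq\mu(j-1\leq f\leq j+2)+\mu\big(F\{f\leq j+2\}\setminus\{f\leq j+2\}\big)\leq4|K|\theta+\delta/2<\delta.$$\end{proof}

Recall that an action is {\em topologically free} if the fixed point set of each $g\neq1$ has empty interior. We write $u_g$ for the canonical unitaries in the crossed product, so that $u_gcu_g^*=c\circ g^{-1}$ for $c\in C(X)$, and $E$ for the faithful conditional expectation onto $C(X)$.

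\begin{theorem}\label{crossed} Let $G$ act minimally and topologically freely on an infinite compact Hausdorff space $X$. Then $C(X)\rtimes G$ is narrow over $C(X)$.\end{theorem}
\begin{proof} Let $b$ be positive and non-zero. We first recall why there is a non-zero $h\in C(X)_+$ with $h\precsim b$. Assume $\|E(b)\|=1$, and choose a finite sum $b'=\sum c_gu_g$ with $\|b-b'\|<1/8$. By topological freeness, there is a non-empty open subset of $\{E(b)>3/4\}$ that is disjoint from its translates by the elements $g\neq1$ occurring in $b'$. Let $c\geq0$ have norm one and be supported in this set. Then $cb'c=cE(b')c$, so $\|cbc-cE(b)c\|<1/4$. By (C1) we may take $h=(cE(b)c-1/4)_+$.

The space $X$ has no isolated points. By minimality there are a non-empty open set $V$ and $t_1,\dots,t_{15}\in G$ such that the sets $t_iV$ are pairwise disjoint subsets of $\{h>0\}$. Choose a continuous $\varphi:X\to[0,1]$ that vanishes outside $V$ and has infinite range. Let $Y$ be the spectrum of the unital $C^*$-algebra generated by the translates of $\varphi$, and let $\pi:X\to Y$ be the factor map. Then $Y$ is infinite and minimal, and section 4 applies to $Y$ and $\varphi$. Let $\delta$ be given by Theorem~\ref{comparison}.

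It suffices to show that, for each finite $F\subseteq G$ containing $1$, the set $\sum_{g\in F}C(X)u_g$ has width at most $h$. Take $f$ and $S_j$ from Lemma~\ref{height}, and let $e_j=\chi(f\circ\pi-j)$. By Theorem~\ref{comparison}, $S_j\prec15U$. Pull this back to $X$ and compose with $t_1,\dots,t_{15}$. We obtain compact sets $C_i$ covering $\pi^{-1}(S_j)$, and elements $g_i\in G$, such that the $g_iC_i$ are pairwise disjoint subsets of $\{h>0\}$.

Choose $c_i\in C(X)_+$ equal to $1$ on $C_i$, such that the sets $g_i\,\mathrm{supp}(c_i)$ are still pairwise disjoint subsets of $\{h>0\}$. Then $m_j=\min(1,\sum_ic_i)$ equals $1$ on $\pi^{-1}(S_j)$, and
$$m_j\precsim\bigoplus_ic_i\sim\sum_ic_i\circ g_i^{-1}\precsim h.$$
For $g\in F$ and $c\in C(X)$ we have
$$(1-e_{j-1})\,cu_g\,e_{j+1}=(1-e_{j-1})\,c\,(e_{j+1}\circ g^{-1})\,u_g.$$
The coefficient of $u_g$ vanishes outside $\pi^{-1}(S_j)$, so this element is annihilated on the left by $1-m_j$.\end{proof}

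\section{The Main Theorem}

\begin{theorem}\label{criterion} A finite simple unital $C^*$-algebra that is narrow has stable rank one.\end{theorem}
\begin{proof} Let $A$ be narrow over $D=C(X)$. Suppose first that $X$ has an isolated point, and let $q\in D$ be the corresponding projection. By Lemma~\ref{below}, $q\precsim b$ for every non-zero $b\in A_+$. If $qAq$ contained two non-zero orthogonal positive elements, $q$ would be equivalent to a proper subprojection of itself, contrary to finiteness. So $qAq=\mathbb Cq$, and $A$ is a matrix algebra. We may therefore assume that $X$ has no isolated points.

Let $a\in A$ be non-invertible and let $\epsilon>0$. Since $A$ is finite, $a$ is neither left nor right invertible. Apply Lemma~\ref{zero} to $a$, obtaining $u$ and an open set. Apply it again to $(au)^*$ inside that open set, obtaining $u'$ and $V$. Then $a'=u'^*au$ satisfies
$$\|a'x\|\leq\epsilon\|x\|,\qquad\|xa'\|\leq\epsilon\|x\|\qquad(x\in C_0(V)).$$
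Choose a positive contraction $k_0\in D$ that vanishes on a non-empty open set and has $1-k_0\in C_0(V)$. Then $\|a'-k_0a'k_0\|\leq2\epsilon$.

Choose non-zero positive contractions $k,h_1,h_2,h_3\in D$ with pairwise disjoint closed supports and with $kk_0=k_0$. By Lemma~\ref{below} we can arrange that $h_3\precsim h_2\precsim h_1$. Since $A$ is narrow, there is $a''$ with $\|a'-a''\|<\epsilon$ such that $\{a''\}$ has width at most $h_3$. Lemma~\ref{sweep} applies to $k_0a''k_0$, which therefore lies in $\overline{\GL(A)}$. Hence $a'$, and with it $a$, is within $3\epsilon$ of $\overline{\GL(A)}$.\end{proof}

\begin{theorem}\label{main} Let $A$ be an infinite dimensional simple $C^*$-algebra which is either
\begin{enumerate}
\item a limit of DSH algebras with diagonal maps, or
\item a crossed product $C(X)\rtimes G$, where $X$ is a compact Hausdorff space and $G$ is a discrete amenable group.
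\end{enumerate}
Then $A$ has stable rank one. More generally, $A\otimes B$ has stable rank one for every simple unital $C^*$-algebra $B$ such that $A\otimes B$ is finite, and in particular for every simple unital $B$ with a tracial state.\end{theorem}
\begin{proof} A crossed product of $C(X)$ by a discrete amenable group is simple exactly when the action is minimal and topologically free \cite{as}. So in case (2) the action has these properties, and $X$ is infinite because $A$ is infinite dimensional. By Theorems~\ref{dsh} and \ref{crossed}, $A$ is narrow in both cases. The algebra $A\otimes B$ is simple by Takesaki's theorem, and it is narrow by Lemma~\ref{tensor}. If it is finite, Theorem~\ref{criterion} applies.

Finally, $A$ has a tracial state. In case (1) it is a unital limit of algebras with tracial states, and in case (2) there is an invariant measure. If $B$ has a tracial state, as $\mathbb C$ does, then so does the simple algebra $A\otimes B$, which is therefore finite.\end{proof}

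No bound on the stable rank of $B$ is required. For instance, $B$ may be any of the simple AH algebras of higher stable rank constructed by Villadsen \cite{vil}.

\begin{cor} For every minimal topologically free action of a discrete amenable group $G$ on a compact Hausdorff space $X$, and in particular for every free minimal action, the crossed product $C(X)\rtimes G$ has stable rank one.\end{cor}
\begin{proof} The crossed product is simple by \cite{as}. It is either a matrix algebra or covered by Theorem~\ref{main}.\end{proof}

\end{document}
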